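# The Calderón problem with local data and potentials in $L^{n/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in dimension $n\ge3$ a complex potential in $L^{n/2}$ is determined by the Cauchy data of the Schrödinger equation on an arbitrary nonempty open subset of the boundary. This removes the geometric conditions from the partial data theorem of Kenig, Sjöstrand and Uhlmann and lowers its integrability assumption to the critical one. We only require that the set carrying the Dirichlet data meet the set where the Neumann data are observed. This requirement cannot be dropped, even for smooth potentials in a ball.

**Keywords and Phrases:** Dirichlet to Neumann map, local data, Carleman estimates, unbounded potentials.

**Mathematics Subject Classification:** 35R30.

## 1 Introduction

In electrical impedance tomography one tries to find the conductivity of a body from voltages and currents on its surface. The mathematical problem goes back to Calderón [C]. For regular conductivities it reduces to the question whether the Dirichlet to Neumann (DN) map of $-\Delta+q$ determines $q$. For $n\ge3$ and data on the whole boundary this was proved by Sylvester and Uhlmann [SU]. It remains true for $q\in L^{n/2}$; see [DKS] and the references there.

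For partial data, Bukhgeim and Uhlmann [BU] needed observations on about half of the boundary. Kenig, Sjöstrand and Uhlmann [KSU] determined $q\in L^\infty$ from Dirichlet data near the back face and Neumann data near the front face of the boundary, as seen from a point outside the convex hull. Other geometries were treated in [I, KS], and $L^{n/2}$ potentials in [CT]. These results all restrict the inaccessible part of the boundary. For data on one arbitrary open set, uniqueness was obtained in the plane [IUY] and for the linearized problem [DKSU]. Uhlmann and Wang [UW] recover the potential near the accessible set in strictly convex three-dimensional domains.

The closest result to ours is in a recent preprint of OpenAI [O]. It shows that a $C^\infty$ metric, and hence a $C^\infty$ conductivity, is determined by data on an arbitrary open set. Chen, Jiang, Liu and Tao [CJLT] recover smooth real potentials on a given manifold from the DN map. The proof in [O] iterates bounds on derivatives of the difference of the coefficients. Here we assume no derivatives.

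Let $\Omega\subset\mathbf R^n$, $n\ge3$, be a bounded connected open set with Lipschitz boundary. Let $q\in L^{n/2}(\Omega)$ be complex valued, and assume that
$$0\text{ is not a Dirichlet eigenvalue of }-\Delta+q\text{ in }\Omega.\tag{1.1}$$
The DN map $\mathcal N_q:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is defined by
$$\langle\mathcal N_qf,v|_{\partial\Omega}\rangle=\int_\Omega(\nabla u\cdot\nabla v+quv)\,dx,\qquad v\in H^1(\Omega),$$
where $u\in H^1(\Omega)$ solves $(-\Delta+q)u=0$, $u|_{\partial\Omega}=f$. The exponent $n/2$ is the smallest one for which this form is bounded on $H^1$.

**Theorem 1.1.** *Let $q_1,q_2\in L^{n/2}(\Omega)$ satisfy (1.1). Let $\Gamma_D,\Gamma_N\subset\partial\Omega$ be open sets with $\Gamma_D\cap\Gamma_N\ne\emptyset$, and assume that*
$$\mathcal N_{q_1}f=\mathcal N_{q_2}f\ \text{ in }\Gamma_N\quad\text{for all }f\in H^{1/2}(\partial\Omega)\text{ with }\operatorname{supp}f\subset\Gamma_D.\tag{1.2}$$
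*Then $q_1=q_2$.*

The two sets in [KSU, Theorem 1.1] always intersect, so that theorem is a special case. As far as we know, Theorem 1.1 is new already for bounded potentials, in every dimension $n\geq3$.

One would like to allow any two nonempty open sets, but that statement is false.

**Theorem 1.2.** *Let $\Omega$ be a ball and let $\Gamma_D,\Gamma_N$ be spherical caps with disjoint closures. There are distinct nonnegative $q_1,q_2\in C^\infty(\overline\Omega)$ satisfying (1.2).*

In a ball the front and back faces are complementary caps. Thus the theorem of [KSU] fails if both faces are shrunk, however slightly. Theorem 1.2 adapts the isospectrality mechanism found on cylinders by Daudé, Kamran and Nicoleau [DKN]. We do not treat disjoint sets whose closures touch.

For the conductivity equation $\operatorname{div}(\gamma\nabla u)=0$, let $\mathcal N_\gamma f=\gamma\partial_\nu u|_{\partial\Omega}$.

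**Corollary 1.3.** *Let $\partial\Omega$ be smooth and let $\gamma_1,\gamma_2\in C^2(\overline\Omega)$ be strictly positive. If $\Gamma_D\cap\Gamma_N\neq\emptyset$ and (1.2) holds for $\mathcal N_{\gamma_1},\mathcal N_{\gamma_2}$, then $\gamma_1=\gamma_2$.*

Indeed, the data determine $\gamma$ and $\partial_\nu\gamma$ on $\Gamma=\Gamma_D\cap\Gamma_N$ (see [KV], and [KY] for finite smoothness). They therefore determine $\mathcal N_q$ on $\Gamma$ for $q=\Delta\sqrt\gamma/\sqrt\gamma$, and Theorem 1.1 gives $q_1=q_2$. Then $\sqrt{\gamma_1}-\sqrt{\gamma_2}$ is a solution with zero Cauchy data on $\Gamma$, so it vanishes.

The general scheme of our proof is that of [O]. One continues a kernel that solves the first equation in $x$ and the second in $y$ towards the diagonal, and regards it as an operator transferring solutions of one equation to the other. Spherical harmonics in $x-y$ are also used there. What is new is the way we reach the diagonal and control the kernel near it.

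The paper is organized as follows. Section 2 recalls an $L^p$ Carleman estimate and its conformal images. In Section 3 we construct the transfer operator, and in Section 4 we show that it is local, with a quantitative bound. Section 5 proves a Carleman estimate in two sets of variables. We use it in Section 6 to show that the transfer operator is the identity, which gives Theorem 1.1. Theorem 1.2 is proved in Section 7.

## 2 Remarks about Carleman weights and propagation of smallness

Put $p=2n/(n-2)$ and $p'=2n/(n+2)$. We write $\|u\|_A$ for the norm in $L^p(A)$ and $\|u\|_r$ for the norm in $L^r$. Let $P=-\Delta+q$. By a solution of $Pu=0$ we mean a solution in $L^p_{\rm loc}$. It then belongs to $W^{2,p'}_{\rm loc}\subset H^1_{\rm loc}$. We call $q$ *small* if $\|q\|_{n/2}\le\delta$, where $\delta>0$ depends only on $n$ and may be decreased finitely many times. Every $q\in L^{n/2}$ is small on sufficiently small balls.

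If $q$ is small and $\chi$ is a real cutoff, testing the equation with $\chi^2\bar u$ gives Caccioppoli's inequality
$$\|\nabla(\chi u)\|_2\le C\|u\nabla\chi\|_2 .\tag{2.1}$$
We use it without comment to bound $[P,\chi]u$ in $L^{p'}$ by the $L^p$ norm of $u$ near $\operatorname{supp}\nabla\chi$. For cutoffs on a scale $h$ the constant is $O(h^{-C})$.

Kenig, Ruiz and Sogge [KRS] proved that
$$\|e^{\eta\cdot x}w\|_p\le C_n\|e^{\eta\cdot x}\Delta w\|_{p'}$$
for all $\eta\in\mathbf R^n$ and all compactly supported $w\in W^{2,p'}$. Let $\Theta$ be a Möbius transformation with conformal factor $|\Theta'|$. The Kelvin transform $w\mapsto|\Theta'|^{(n-2)/2}w\circ\Theta$ preserves $\|w\|_p$ and $\|\Delta w\|_{p'}$. It takes solutions to solutions for the potential $|\Theta'|^2q\circ\Theta$, which has the same $L^{n/2}$ norm as $q$. We call $\phi=\eta\cdot\Theta+\text{const}$ a *Möbius weight*. For small $q$ we obtain
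$$\|e^\phi w\|_p\le 2C_n\|e^\phi Pw\|_{p'}\tag{2.2}$$
for every Möbius weight and every $w\in W^{2,p'}$ with compact support away from the pole of $\Theta$.

The next lemma concerns the inequality
$$\|u\|_S\le C\|u\|_A^\theta\|u\|_O^{1-\theta}\quad\text{for all solutions }u\in L^p(O).\tag{2.3}$$

**Lemma 2.1.** *Let $O$ be open and $q\in L^{n/2}(O)$.*

*(a) Let $B$ be an open ball, $x_*\in O\cap\partial B$ and $0<\theta<1$. Then (2.3) holds for some neighborhood $S$ of $x_*$ and some open $A\Subset B\cap O$.*

*(b) If $O$ is connected, $A\subset O$ is open and nonempty, and $S\Subset O$, then (2.3) holds for some $\theta>0$.*

*Proof.* (a) Choose a Möbius weight $\phi$ such that $\{\phi>0\}$ is a smaller ball in $B$, tangent at $x_*$. Take a cutoff $\chi_1$ with small support, equal to 1 near $x_*$. For some $c>0$ the set $\operatorname{supp}\nabla\chi_1\cap\{\phi\ge-c\}$ is compact in $B$. Let $\chi=\chi_1\chi_2(\phi/\eta)$, where $\eta>0$ is small, $\chi_2=1$ on $(-\infty,1]$ and $\chi_2=0$ on $[2,\infty)$. Then $\operatorname{supp}\nabla\chi$ lies in the union of $\{\phi\le-c\}$ and a compact subset of $B\cap\{\phi\le2\eta\}$.

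Apply (2.2) to $\chi u$ with the weight $\tau\phi$. On a neighborhood $S$ of $x_*$ where $\chi=1$ and $\phi>-\eta$, we get
$$\|u\|_S\le C\big(e^{3\eta\tau}\|u\|_A+e^{-(c-\eta)\tau}\|u\|_O\big),\qquad\tau\ge0 .$$
This gives (2.3) with the exponent $(c-\eta)/(c+2\eta)$, which tends to 1 as $\eta\to0$.

(b) The points near which (2.3) holds for some $\theta>0$ form an open set containing $A$. By (a), no ball in this set touches its complement in $O$. Hence the set is all of $O$. $\square$

In particular, a solution in a connected open set vanishes if it vanishes on a nonempty open subset. This unique continuation property is due to Jerison and Kenig [JK].

## 3 Construction of the transfer operator

Assume (1.2) and put $P_j=-\Delta+q_j$. Let $X=\Omega\cup B_*$, where $B_*$ is a ball centered on $\partial\Omega$ with $\overline{B_*}\cap\partial\Omega\subset\Gamma_D\cap\Gamma_N$. Extend both potentials to $X$ by a large positive constant $c$.

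The Dirichlet problems in $X$ are then uniquely solvable. Otherwise there would be null solutions $u_c\in H^1_0(X)$ with $\|u_c\|_2=1$ and $c\to\infty$. They are bounded in $H^1$, and $c\int_{X\setminus\Omega}|u_c|^2$ is bounded. A weak limit would contradict (1.1).

Let $G_j:L^{p'}(X)\to H_0^1(X)$ be the Green operators. They are symmetric for the bilinear pairing. If $f$ vanishes in $\Omega$, replace $G_1f$ inside $\Omega$ by the $P_2$-solution with the same trace. Elements of $H_0^1(X)$ have traces on $\partial\Omega$ supported in $\Gamma_D\cap\Gamma_N$, so (1.2) shows that the new function is $G_2f$. Thus $G_1f=G_2f$ in $X\setminus\overline\Omega$.

Let $U$ be a component of $X\setminus\operatorname{supp}(q_1-q_2)$ that meets $X\setminus\overline\Omega$. Unique continuation, symmetry, and unique continuation again give
$$G_1f=G_2f\ \text{ in }U\quad\text{for all }f\in L^{p'}(U).\tag{3.1}$$
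Suppose that $q_1\ne q_2$. Then $U\ne X$, so there is an open ball $B_0\subset U$ with a point
$$x_*\in X\cap\partial B_0\cap\operatorname{supp}(q_1-q_2).$$
We shall reach a contradiction by proving that $q_1=q_2$ near $x_*$.

The following lemma is a version of the cross theorem for separately harmonic functions; compare [O]. Its proof uses Runge approximation by duality, as in [RS].

**Lemma 3.1.** *Let $O,O'\subset X$ be disjoint open sets. Suppose that (2.3) holds for $P_1$ with open sets $S\subset O$, $A\subset U\cap O$ and exponent $\theta$. Suppose that it holds for $P_2$ with $S'\subset O'$, $A'\subset U\cap O'$ and exponent $\theta'$, and that $\theta+\theta'>1$. Then for each $f\in L^{p'}(S)$ there is a solution of $P_2v=0$ in $S'$ with $v=G_1f$ in $S'\cap U$ and $\|v\|_{S'}\le C\|f\|_{p'}$.*

*Proof.* Let $\|f\|_{p'}=1$ and $t\geq1$. For $P_1$-solutions $w$ in $O$, (2.3) gives
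$$\Big|\int fw\Big|\le C\big(t^{1-\theta}\|w\|_A+t^{-\theta}\|w\|_O\big).$$
By the Hahn–Banach theorem, $\int fw=\int(h_t+e_t)w$ for some $h_t\in L^{p'}(A)$ and $e_t\in L^{p'}(O)$ of norms $O(t^{1-\theta})$ and $O(t^{-\theta})$. Taking $w=G_1g$ with $g$ supported in $O'$, we get
$$\|G_1f-G_1h_t\|_{O'}\le Ct^{-\theta}.$$
The function $v_t=G_2h_t$ is a $P_2$-solution in $O'$, and it equals $G_1h_t$ in $U$ by (3.1). Hence $v_{2t}-v_t$ is $O(t^{-\theta})$ in $L^p(A')$ and $O(t^{1-\theta})$ in $L^p(O')$. By (2.3) it is $O(t^{1-\theta-\theta'})$ in $L^p(S')$. We take $v=\lim_k v_{2^k}$. $\square$

Write $B_r=B(x_*,r)$ and $\Sigma_r=\{r<|x-x_*|<3r\}$. Fix $r_3$ so small that $B_{4r_3}\subset X$, that both potentials are small in $B_{4r_3}$, and that $4r_3$ is less than the radius of $B_0$. We use Lemma 2.1(b) for a shell and then Lemma 2.1(a) for a small ball. This gives $r_1\ll r_2\ll r_3$ such that Lemma 3.1 applies to both pairs
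$$(S,S')=(\Sigma_{r_3},B_{3r_2}),\qquad(S,S')=(B_{3r_1},\Sigma_{r_2}).$$

Let $x_0$ be the point at distance $\rho\ll r_1$ from $x_*$ on the radius of $B_0$ ending at $x_*$. Let $u$ be a $P_1$-solution in $B_{4r_3}\setminus\overline B(x_0,\rho/3)$. For a suitable cutoff equal to 1 on $B_{2r_3}\setminus B(x_0,\rho/2)$ we have $\chi u=G_1(f_3+f_0)$, with $f_3$ supported in $\Sigma_{r_3}$ and $f_0$ in $\overline B(x_0,\rho/2)\subset U$.

Let $v_3$ be given by Lemma 3.1 for $f_3$, and put $Tu=v_3+G_2f_0$. This is a $P_2$-solution in $B_{3r_2}\setminus\overline B(x_0,\rho/2)$, and it equals $u$ on the part of this set that lies in $U$. These properties determine $Tu$, so $T$ is linear.

We may instead place the inner cutoff in $\Sigma_{r_1}$ and apply Lemma 3.1 to both sources. By unique continuation this produces the same function in $\Sigma_{r_2}$. Therefore
$$\|Tu\|_{\Sigma_{r_2}}\le C\|u\|_{B_{4r_3}\setminus B_{r_1}}.\tag{3.2}$$

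Now perform the inversion $x\mapsto\rho(x-x_0)/|x-x_0|^2$. It sends $x_*$ to the unit sphere and $B(x_0,\rho)$ to $\{|x|>1\}$. It sends the complement of $B_{r_1}$ into $B(0,\varepsilon)$, where $\varepsilon=3\rho/r_1$. The image of $\Sigma_{r_2}$ contains $\{\varepsilon'<|x|<2\varepsilon'\}$, where $\varepsilon'=2\rho/(5r_2)$.

Keep the transformed potentials on the part of the image of $B_{4r_3}$ that lies in $B(0,3)$, and replace them by 0 elsewhere. Since $\rho$ is arbitrarily small, Theorem 1.1 follows from (3.2) and the next statement.

**Proposition 3.2.** *There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Let $q_1,q_2\in L^{n/2}(\mathbf R^n)$ be small and equal for $|x|>1$. Let $\mathcal S$ be the space of $P_1$-solutions in $B(0,3)$, and let $0<2\varepsilon'<\varepsilon\le\varepsilon_0$. Suppose that a linear map $T$ from $\mathcal S$ to $P_2$-solutions in $\{\varepsilon'<|x|<2\}$ satisfies*
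$$Tu=u\ \text{ for }1<|x|<2,\qquad\|Tu\|_{\{\varepsilon'<|x|<2\varepsilon'\}}\le C\|u\|_{B(0,\varepsilon)}.\tag{3.3}$$
*Then $q_1=q_2$ for $|x|>1/2$.*

Sections 4–6 are devoted to the proof.

## 4 More use of the Carleman estimate: locality

Let $G:\dot H^{-1}(\mathbf R^n)\to\dot H^1(\mathbf R^n)$ be the inverse of $P_1$, which exists because $q_1$ is small. Let $D\Subset B(0,3)$ be a ball. Then
$$g\in L^{p'}(D)\ \text{ and }\int gu=0\text{ for all }u\in\mathcal S\quad\Longrightarrow\quad\operatorname{supp}Gg\subset\overline D.\tag{4.1}$$
Indeed, testing with $u=Gf$ for $f$ supported outside $B(0,3)$ shows that $Gg$ vanishes there, and unique continuation applies. Such a $g$ then annihilates every solution defined near $\overline D$. This gives the Runge property: every such solution is a limit in $L^p(D)$ of elements of $\mathcal S$.

We first prove a lemma of Paley–Wiener type.

**Lemma 4.1.** *Let $\Theta$ be a Möbius transformation with $1/2\le|\Theta'|\le2$ on $\overline D$. Let $0<h\le r\le1$ and $B(0,r+4h)\subset\Theta(D)$. Suppose that a seminorm $L$ on $\mathcal S$ satisfies*
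$$L(u)\le Me^{\tau r}\|e^{-\tau\omega\cdot\Theta}u\|_D,\qquad\tau\ge0,\ \omega\in S^{n-1}.$$
*Then $L(u)\le CMh^{-C}\|u\|_{\Theta^{-1}B(0,r+4h)}$, with $C=C(n)$.*

*Proof.* By the Hahn–Banach theorem we may assume that $L$ is the modulus of a linear functional. Put $\phi_\omega=\omega\cdot\Theta$. For $k=0,1,\dots$ the functional is represented by some $g_{k,\omega}\in L^{p'}(D)$ with $\|e^{k\phi_\omega}g_{k,\omega}\|_{p'}\le Me^{kr}$. We take $g_{0,\omega}=g_0$ independent of $\omega$.

By (4.1), all the functions $v_{k,\omega}=Gg_{k,\omega}$ equal $v_0=Gg_0$ outside $\overline D$. So (2.2) gives
$$\|e^{k\phi_\omega}(v_{k+1,\omega}-v_{k,\omega})\|_p\le CMe^{kr}.$$
Hence $v_{k,\omega}$ converges to a solution $v_\omega$ outside $E_\omega=\{x\in\overline D:\phi_\omega(x)\le r\}$. Its norm on $D\cap\{\phi_\omega\ge r+h\}$ is at most $CM/h$.

The complement of $E_\omega\cup E_{\omega'}$ is connected, since each of its points in $\overline D$ can be moved out of $\overline D$ along a ray in the $\Theta$ coordinates. By unique continuation, the $v_\omega$ fit together to form a solution $v$ outside $\Theta^{-1}\overline B(0,r)$. Using $O(h^{1-n})$ directions $\omega$, we see that $v$ has norm at most $CMh^{-n}$ on $\{r+2h<|\Theta|<r+4h\}$.

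Let $\chi$ pass from 0 on the inside to 1 on the outside within this shell. Then $\chi v-v_0$ is supported in $\overline D$. Thus $\int g_0u=\int u\,[P_1,\chi]v$ for $u\in\mathcal S$, which gives the estimate. $\square$

We say that $T$ has the property $\mathcal L(a,r,M)$, where $M\ge1$, if
$$\|Tu\|_{B(y,r)}\le M\|u\|_{B(y,4r)}\qquad\text{for }a\le|y|\le3/2,\ u\in\mathcal S .$$
We have $P_2(Tu-u)=(q_1-q_2)u$, and $Tu-u$ vanishes for $|x|>1$. Cut this function off in $\{\varepsilon'<|x|<2\varepsilon'\}$ and use (2.2) and (3.3). We get
$$\|e^{-\tau\omega\cdot x}Tu\|_{\{\varepsilon<|x|<2\}}\le Ce^{2\varepsilon\tau}\|e^{-\tau\omega\cdot x}u\|_{B(0,2)} .$$
Now apply Lemma 4.1 with $L(u)=\|Tu\|_{B(y,\varepsilon)}$, $D=B(0,2)$, $\Theta(x)=x-y$, $r=3\varepsilon$ and $h=\varepsilon/4$. It shows that
$$\mathcal L(1/8,\varepsilon,M_0)\text{ holds for some }M_0.\tag{4.2}$$

The next lemma improves the radius. Its constants depend only on $n$.

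**Lemma 4.2.** *Let $1/8\le a\le1/4$, let $r$ be sufficiently small, and put $s=\log(1/r)$. Then $\mathcal L(a,r,M)$ implies $\mathcal L(a+11/s,\ r^2,\ e^{Cs^{18}}M)$.*

*Proof.* Put $N=s^2$, $\ell=N^{-3}$, $\kappa=e^{-3N}$, $b=a+2\ell$, and
$$r_t(y)=40r\exp\big(-t(|y|^2-b^2)\big),\qquad1\le t\le N,\quad a\le|y|\le3/2 .$$
Then $e^{N/2}\kappa\le r_t(y)\le50r$. Consider the estimate
$$\|Tu\|_{B(y,\kappa)}\le M_t\|u\|_{B(y,r_t(y))},\qquad a\le|y|\le3/2 .\tag{4.3}$$
It holds for $t=1$ with $M_1=M$. For every $t$ it holds with the constant $M$ when $|y|\le b$ or $|y|\ge5/4$.

Assuming (4.3) for $t$, we prove it for $t\le t'\le t+N^{-7}$ at a point $y_0$ with $b\le|y_0|\le5/4$. Let $D=B(y_0,3\ell)$, $\rho=r_t(y_0)$ and $c=ty_0$. Write $\xi=y-y_0$ and consider the Möbius transformations
$$\Theta_c(y)=\frac{\xi-|\xi|^2c}{1-2c\cdot\xi+|c|^2|\xi|^2},\qquad|\Theta_c'(y)|=\frac1{1-2c\cdot\xi+|c|^2|\xi|^2}.$$
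We have $r_t(y)=\rho\exp(-2c\cdot\xi-t|\xi|^2)$ and $t^3\ell^3\le t\ell^2/N$. So in $D$,
$$r_t(y)|\Theta_c'(y)|=\rho\big(1-t|\xi|^2+Q(\xi)+O(t\ell^2/N)\big),\qquad Q(\xi)=2(c\cdot\xi)^2-|c|^2|\xi|^2 .$$

Fix $\omega\in S^{n-1}$ and let $\phi=\omega\cdot\Theta_c$. Put $\beta=2(c\cdot\omega)c-|c|^2\omega$ and
$$\psi=\omega\cdot\Theta_{c+\rho\beta}+\rho(1-\ell^2/2).$$
Differentiating $\Theta_c$ with respect to $c$, we find in $D$ that
$$\psi=\phi+\rho\big(1-\ell^2/2+\widetilde Q(\xi)+O(t\ell^2/N)\big),\qquad\widetilde Q(\xi)=2(\beta\cdot\xi)(\omega\cdot\xi)-(\beta\cdot\omega)|\xi|^2 .$$
Expanding the two forms shows that $\widetilde Q-Q$ is twice the Gram determinant of $c,\xi,\omega$. Hence $\widetilde Q\ge Q$.

Moreover,
$$\sup_{B(y,r_t(y))}\phi\le\phi(y)+r_t(y)|\Theta'_c(y)|+O(t\rho^2),$$
and $t\rho$ and $\kappa/\rho$ are smaller than any fixed power of $1/N$. It follows that
$$\sup_{B(y,r_t(y))}\phi\le\inf_{B(y,\kappa)}\psi\qquad\text{when }\ell\le|y-y_0|\le2\ell .$$
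For these $y$, (4.3) gives
$$e^{-\tau\inf_{B(y,\kappa)}\psi}\,\|Tu\|_{B(y,\kappa)}\le M_t\|e^{-\tau\phi}u\|_D,\qquad\tau\geq0 .$$

Cut off $Tu$ in the shell $\ell\le|y-y_0|\le2\ell$, cover the shell by balls $B(y,\kappa/2)$, and apply (2.2) with the Möbius weight $-\tau\psi$. Since $\psi\le\rho(1-\ell^2/3)$ in $B(y_0,\kappa)$, we obtain
$$\|Tu\|_{B(y_0,\kappa)}\le\kappa^{-C}M_t\,e^{\tau\rho(1-\ell^2/3)}\|e^{-\tau\omega\cdot\Theta_c}u\|_D$$
for all $\tau\geq0$ and all $\omega$. Lemma 4.1 with $h=\kappa$ bounds the left side by $\kappa^{-C}M_t\|u\|_{B(y_0,\rho(1-\ell^2/4))}$. Finally,
$$r_{t'}(y_0)\ge\rho e^{-2N^{-7}}\ge\rho(1-\ell^2/4).$$
So (4.3) holds for $t'$ with $M_{t'}=e^{CN}M_t$.

After $O(N^8)$ steps we reach $t=N$ with $M_N\le e^{CN^9}M$. For $|y|\ge a+10/s$ we have $r_N(y)\le40re^{-2s}\le r^2$. Covering balls of radius $r^2$ by balls of radius $\kappa$ completes the proof. $\square$

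We iterate Lemma 4.2, starting from (4.2), with the radii $\varepsilon^{2^j}$. The total increase of $a$ is at most $22/\log(1/\varepsilon)$, which is less than $1/8$ if $\varepsilon_0$ is small. One more covering gives the following result.

**Proposition 4.3.** *Let $\mathcal A=\{1/3<|y|<4/3\}$. For $y\in\mathcal A$, $0<r\le1/20$ and $u\in\mathcal S$,*
$$\|Tu\|_{B(y,r)}\le M(r)\|u\|_{B(y,2r)},\qquad M(r)=C\exp\big(C\log^{18}(1/r)\big).\tag{4.4}$$

By the Runge property, $T$ now extends to $P_1$-solutions on arbitrary open subsets of $\mathcal A$. The extension takes them to $P_2$-solutions on the same sets, commutes with restriction, and satisfies (4.4).

## 5 A Carleman estimate in two sets of variables

For $(x,y)\in\mathbf R^{2n}$ put $m=(x+y)/2$ and $z=x-y$. Fix $d_*\in[0,1]$ and a large parameter $N$, and set
$$s=\log(1/|z|),\qquad d=d_*-m_n,\qquad\sigma=s+Nd,$$
$$F(\sigma)=\frac\sigma4+\Big(\sigma-\frac N{10}\Big)_+^{20},\qquad e^{\Phi}=|z|^{(n-3)/2}e^{-F(\sigma)}.$$
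The function $F$ is convex, with $F'\ge1/4$ and $F''\le CF'$. We use the norms
$$[V]_\alpha=\big\||z|^\alpha e^\Phi V\big\|_2,\qquad\|V\|_Y=\|V\|_{L^p_xL^2_y}+\|V\|_{L^p_yL^2_x}.$$
From now on $P_1$ and $q_1$ act in $x$, while $P_2$ and $q_2$ act in $y$. Constants in this section depend only on $n$.

**Proposition 5.1.** *Let $q_1,q_2$ be small and $N$ large. Let $V\in H^1(\mathbf R^{2n})$ be supported in $\{|m|\le2,\ \log^2N\le s\le N\}$, with $P_1V,P_2V\in L^2$. Then*
$$[V]_{-1/2}+\|e^\Phi V\|_Y\le N^C\big([P_1V]_{1/2}+[P_2V]_{1/2}\big).$$

With $g=\frac12(P_2-P_1)V$ and $g'=-\frac12(P_1+P_2)V$, the two equations become
$$\nabla_m\cdot\nabla_zV=\tfrac12(q_1-q_2)V+g,\qquad\big(\Delta_z+\tfrac14\Delta_m\big)V=\tfrac12(q_1+q_2)V+g'.\tag{5.1}$$
At each frequency in $m$, the first one is a transport equation in $z$. We use this to gain half a derivative in $m$, and then treat the low frequencies by spherical harmonics.

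Let $\mu,\nu$ be the variables dual to $m,z$. We write $\hat v$ for the Fourier transform in $m$ and $\tilde v$ for the full transform. The first lemma is a variant of an embedding of Haberman [H].

**Lemma 5.2.** *For $\tau>0$ and $\omega\in S^{n-1}$,*
$$\|v\|_Y^2\le C\int\big(|\mu\cdot\nu|+\tau|\mu\cdot\omega|+|\mu|^21_{|\mu|>16\tau}\big)|\tilde v|^2\,d\mu\,d\nu .$$

*Proof.* If $\xi,\eta$ are dual to $x,y$, then $\mu=\xi+\eta$ and $2\mu\cdot\nu=|\xi|^2-|\eta|^2$. By symmetry it suffices to bound the $L^p_xL^2_y$ norm. By Plancherel's theorem in $y$ and Minkowski's inequality, we may fix $\eta$ and estimate a function of $x$ in $L^p$.

Put $W=|\mu\cdot\nu|+\tau|\mu\cdot\omega|$. Where $|\mu|>16\tau$ or $W\ge\tau^2$, the weight in the integral is at least $|\xi+\eta|^2/C$. That part is handled by Sobolev's inequality.

Now let $E\le\tau^2$ and let $v_E$ be the part where $E/2\le W<E$. There $\xi\cdot\omega$ lies in an interval of length $2E/\tau$. For each value of $\xi\cdot\omega$, the remaining variables lie in a set $\{\xi'\in\mathbf R^{n-1}:||\xi'|^2-R|\le2E\}$, with $R\in\mathbf R$. A function on $\mathbf R^{n-1}$ with spectrum in this set satisfies
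$$\|u\|_p\le CE^{1/2-1/(2n)}\|u\|_2 .$$
For $R\le4E$ this is Bernstein's inequality. For $R>4E$ we use the Stein–Tomas theorem [St], which states that $\|\widehat{f\,dS}\|_{L^p(\mathbf R^{n-1})}\le C\|f\|_{L^2(S^{n-2})}$. In polar coordinates it gives the constant $CE^{1/2}R^{-1/(2n)}$.

The Hausdorff–Young, Minkowski and Hölder inequalities in the direction $\omega$ contribute the factor $C(E/\tau)^{1/n}$. Thus
$$\|v_E\|_p\le C(E/\tau^2)^{1/(2n)}E^{1/2}\|v_E\|_2,$$
and we sum over $E=2^{-j}\tau^2$. $\square$

**Lemma 5.3.** *Replace $\Phi$ by $\Phi_0(z)=\Phi(m_0,z)$ for a fixed $m_0$, also in the norms $[\,\cdot\,]_\alpha$. Let $V\in H^1$ have compact support in $\{z\neq0\}$ and satisfy (5.1) with $g,g'\in L^2$. Then $w=e^{\Phi_0}V$ satisfies*
$$\|w\|_Y^2+\big\||z|^{-1/2}|D_m|^{1/2}w\big\|_2^2\le CJ,\qquad J=[V]_{-1/2}\big([g]_{1/2}+[g']_{1/2}\big).$$

*Proof.* Let $k=z\cdot\nabla\Phi_0=(n-3)/2+F'$. Then $k\ge1/4$ and $|z||\nabla k|\le Ck$. Put
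$$\tau=k/|z|=|\nabla\Phi_0|,\qquad\ell=|z|/\sqrt k,\qquad h(\mu,z)=|\mu\cdot\nabla\Phi_0|+|\mu|/\ell .$$
Note that $|\Phi_0''|\le C\ell^{-2}$ and $h\ge|\mu|/(2|z|)$.

Choose real cutoffs $\chi_\alpha(z)$ with $\sum\chi_\alpha^2=1$ and $|\nabla\chi_\alpha|\le C/\ell$, supported in balls $B_\alpha=B(z_\alpha,c\,\ell(z_\alpha))$ of bounded overlap. For small $c$, the functions $\tau$ and $\ell$ vary by at most a factor 2 on $2B_\alpha$, and $h(\mu,z)$ is comparable there to $h(\mu,z_\alpha)$. Define
$$\|v\|_\alpha^2=\int\big(|\mu\cdot\nu|+h(\mu,z_\alpha)+|\mu|^21_{|\mu|>16\tau(z_\alpha)}\big)|\tilde v|^2,\qquad w_\alpha=\chi_\alpha w,\qquad\mathcal E=\sum_\alpha\|w_\alpha\|_\alpha^2 .$$
The sum $\mathcal E$ is finite. Lemma 5.2 gives $\|v\|_Y\le C\|v\|_\alpha$, so it suffices to prove that $\mathcal E\le CJ$. By Hölder's inequality we also have
$$|\langle q_jv,v'\rangle|\le C\delta\|v\|_\alpha\|v'\|_\alpha.\tag{5.2}$$

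Suppose that $a(\mu,z)$ is bounded and $|\mu\cdot\nabla_za|\le Ch$. We claim that $\|a(D_m,z)w_\alpha\|_\alpha\le C\|w_\alpha\|_\alpha$. To see this, fix $\mu$ and cut off $a$ to $2B_\alpha$. Multiplication by $a$ is bounded on $L^2_z$. It is also bounded in the norm $\|\mu\cdot\nabla v\|_2+H\|v\|_2$, for any number $H\ge h(\mu,z_\alpha)$. Interpolation proves the claim. With (5.2) it gives
$$|\langle q_jw,a(D_m,z)w\rangle|\le C\delta\mathcal E.\tag{5.3}$$

We estimate the three terms of $\mathcal E$ in turn. The first equation in (5.1) reads
$$i\mu\cdot(\nabla_z-\nabla\Phi_0)\hat w=\hat f,\qquad f=\tfrac12(q_1-q_2)w+e^{\Phi_0}g.\tag{5.4}$$

*The term $h$.* Put $t=z\cdot\mu/(\ell|\mu|)$. Then
$$\mu\cdot\nabla\Phi_0=t|\mu|/\ell,\qquad h=(1+|t|)|\mu|/\ell,\qquad\mu\cdot\nabla_zt=(1+O(t^2))|\mu|/\ell .$$
Take $a=a_0(t)$, where $a_0$ is smooth, odd and nondecreasing, $a_0'(0)>0$, and $a_0=\pm1$ outside a small interval around 0. Then
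$$\tfrac12\mu\cdot\nabla_za+a\,\mu\cdot\nabla\Phi_0\ge h/C,\qquad|\mu\cdot\nabla_za|\le Ch .$$
Pair (5.4) with $a\hat w$, take the imaginary part, integrate by parts, and use (5.3). This yields
$$\int h|\hat w|^2\,d\mu\,dz\le C\delta\mathcal E+CJ.\tag{5.5}$$

*The term $|\mu\cdot\nu|$.* By (5.4),
$$i\mu\cdot\nabla_z\hat w_\alpha=\chi_\alpha\hat f+O(h)1_{B_\alpha}\hat w .$$
Pair this with $\operatorname{sgn}(D_m\cdot D_z)w_\alpha$, which has the same norm $\|\cdot\|_\alpha$ as $w_\alpha$. Summing over $\alpha$ and using (5.2) and (5.5), we get
$$\sum_\alpha\int|\mu\cdot\nu||\tilde w_\alpha|^2\le C\delta\mathcal E+CJ.\tag{5.6}$$

*The term $|\mu|^2$.* Let $b=b_0(|\mu|/\tau)$, where $b_0=0$ on $[0,4]$ and $b_0=1$ on $[8,\infty)$. Then $|\nabla_zb|^2+|\mu\cdot\nabla_zb|\le Ch$. Pair the second equation in (5.1) with $-b^2e^{2\Phi_0}\hat V$. The real part of the left side is
$$\|\nabla_z(b\hat w)\|_2^2+\int\Big(\tfrac14b^2|\mu|^2-|\nabla_zb+b\nabla\Phi_0|^2\Big)|\hat w|^2\ \ge\ \int\big(\tfrac18b^2|\mu|^2-Ch\big)|\hat w|^2 .$$
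So (5.3) and (5.5) give
$$\int b^2|\mu|^2|\hat w|^2\le C\delta\mathcal E+CJ.\tag{5.7}$$

Adding (5.5)–(5.7), we obtain $\mathcal E\le C\delta\mathcal E+CJ$. The lemma follows when $\delta$ is small. $\square$

We return to the full weight $\Phi$.

**Lemma 5.4.** *Let $H$ be smooth in $m$ with values in $H^2_z$, and supported in $\{|m|\le3,\ 0\le s\le N\}$. Then*
$$[H]_{-1/2}\le N^C\mathcal R,\qquad\mathcal R=[\nabla_m\cdot\nabla_zH]_{1/2}+[\Delta_zH]_{3/2}+[\nabla_m\Delta_zH]_{3/2}.$$

*Proof.* Write $z=e^{-s}\theta$, $Z=|z|^{n-2}H$ and $R=|z|^n\Delta_zH$. In this proof $\|\cdot\|$ is the $L^2$ norm for $dm\,ds\,d\theta$. Thus $[H]_{-1/2}=\|e^{-F}Z\|$ and $[\Delta_zH]_{3/2}=\|e^{-F}R\|$. The components of degree $j$ in spherical harmonics satisfy
$$(\partial_s+j+n-2)Z_j=W_j,\qquad(\partial_s-j)W_j=R_j ,$$
where the first equation defines $W_j$.

Pairing the first equation with $e^{-2F}Z_j$ gives $\|e^{-F}Z_j\|\le\|e^{-F}W_j\|$. On the support we have $1/4\le F'\le CN^{19}$. So if $j=0$ or $j\geq CN^{19}+1$, the second equation gives $\|e^{-F}W_j\|\le4\|e^{-F}R_j\|$ in the same way. It remains to show that $\|e^{-F}W_j\|\le N^C\mathcal R$ for each of the other $j$.

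Let $\sigma_j$ be the minimum point of $F(\sigma)-j\sigma$. Let $\chi$ be a smooth step function of $\sigma$, equal to 0 for $\sigma\le\sigma_j$ and to 1 for $\sigma\ge\sigma_j+N^{-20}$. Put
$$B(m,\theta)=\int\chi e^{-js}R_j\,ds,\qquad\Pi(m)=e^{j(\sigma_j-Nd)-F(\sigma_j)} .$$
Then
$$e^{-js}W_j+B=\int\big(\chi(\sigma')-1_{s'>s}\big)e^{-js'}R_j(s')\,ds',\qquad\sigma'=s'+Nd .$$
By convexity, $F(\sigma')-j\sigma'\le F(\sigma)-j\sigma+C$ on the support of the integrand. Also $e^{js-F(\sigma)}\le\Pi$. Hence
$$\|e^{-F}W_j\|\le N^C\big(\mathcal R+\|\Pi B\|_{L^2(dm\,d\theta)}\big).\tag{5.8}$$

Let $\zeta=\omega+i\omega'$, with $\omega,\omega'$ orthonormal. Since $(\zeta\cdot z)^j$ is harmonic, we have
$$\beta(m,\zeta):=\int B(m,\theta)(\zeta\cdot\theta)^jd\theta=\int\chi\,(\zeta\cdot z)^j\Delta_zH\,dz .$$
The space of spherical harmonics of degree $j$ is irreducible under rotations and has dimension $O(j^{n-2})$. Moreover $\int|\zeta\cdot\theta|^{2j}d\theta\ge j^{-(n-2)/2}/C$. By Schur orthogonality, $\int|B|^2d\theta$ is therefore at most $N^C$ times the average of $|\beta|^2$ over $\zeta$.

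Put $Q=(\zeta\cdot z)^{j+1}/(j+1)$, so that $\nabla Q=(\zeta\cdot z)^j\zeta$. Integration by parts in $z$ gives
$$\zeta\cdot\nabla_m\beta=\int\Big((\zeta\cdot\nabla_m\chi)(\zeta\cdot z)^j\Delta_zH-\Delta_z(\chi Q)\,\nabla_m\cdot\nabla_zH-Q\,\nabla_z\chi\cdot\nabla_m\Delta_zH\Big)dz .$$
As $Q$ is harmonic, all three integrands are supported where $0\le\sigma-\sigma_j\le N^{-20}$. There $\Pi|z|^j\le Ce^{-F}$. Consequently
$$\|\Pi\,\zeta\cdot\nabla_m\beta\|_{L^2(dm)}\le N^C\mathcal R .$$

On each plane parallel to $\omega$ and $\omega'$, the operator $\zeta\cdot\nabla_m$ is $2\bar\partial$. The weight $\Pi=\text{const}\cdot e^{jNm_n}$ is the modulus of a nonvanishing holomorphic function on that plane. Since $\beta$ is supported in $|m|\le3$, Cauchy's formula gives $\|\Pi\beta\|_{L^2(dm)}\le C\|\Pi\,\zeta\cdot\nabla_m\beta\|_{L^2(dm)}$. We average over $\zeta$ and insert the result in (5.8). $\square$

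*Proof of Proposition 5.1.* Put $\mathcal M=[V]_{-1/2}$ and $\mathcal G=[g]_{1/2}+[g']_{1/2}$. Near the support of $V$ we have $|\nabla_m\Phi|+|z||\nabla_z\Phi|\le CN^{20}$. Testing the second equation in (5.1) with $|z|e^{2\Phi}\overline V$, as in (2.1), gives $[\nabla V]_{1/2}\le N^C(\mathcal M+\mathcal G)$.

Split $V$ by a partition of unity in $m$ on the scale $N^{-20}$. On each piece, freezing $m$ changes $\Phi$ by $O(1)$, and the commutator terms are controlled by the bound just obtained. So Lemma 5.3 applies to each of the $N^C$ pieces.

Let $H$ be the convolution of $V$ in $m$ with a compactly supported mollifier $\varphi_\Lambda$ of width $1/\Lambda$, where $\Lambda\ge N^{20}$. Lemma 5.3 gives
$$\|e^\Phi V\|_Y\le N^C(\mathcal M+\mathcal G),\qquad[V-H]_{-1/2}\le N^C\Lambda^{-1/2}(\mathcal M+\mathcal G).\tag{5.9}$$
By the inequalities of Young, Minkowski and Hölder,
$$[\varphi_\Lambda*(q_jV)]_0\le C\Lambda\|e^\Phi q_jV\|_{L^2_zL^{p'}_m}\le C\Lambda\|e^\Phi V\|_Y .$$
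Now convolve (5.1) with $\varphi_\Lambda$. A derivative in $m$ costs a factor $C\Lambda$, and $|z|\le r_*:=e^{-\log^2N}$ on the support. Hence
$$\mathcal R\le C\mathcal G+r_*^{1/2}\Lambda^3N^C(\mathcal M+\mathcal G).$$
Together with (5.9) and Lemma 5.4, this gives
$$\mathcal M\le N^C\mathcal G+N^C\big(\Lambda^{-1/2}+r_*^{1/2}\Lambda^3\big)(\mathcal M+\mathcal G).$$
Take $\Lambda$ to be a large fixed power of $N$. Since $r_*$ is smaller than every power of $1/N$, we can absorb $\mathcal M$ for large $N$. The bound in $Y$ then follows from (5.9). $\square$

## 6 End of the proof of Theorem 1.1

Suppose that Proposition 3.2 fails. After a rotation,
$$d_*=\max\{y_n:y\in\operatorname{supp}(q_1-q_2)\}\in(1/2,1].$$
By (3.3) and unique continuation, $T$ is the identity in $\mathcal U=\mathcal A\cap(\{|y|>1\}\cup\{y_n>d_*\})$.

**The kernel.** For $x\ne y$ and $y\in\mathcal A$, define $K(x,y)$ by
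$$T(Gf)(y)=\int K(x,y)f(x)\,dx,\qquad y\notin\operatorname{supp}f .$$
Let $B,B'$ be balls of small radius $r$ whose centers are at distance at least $10r$, with $4B'\subset\mathcal A$. Rescale them to have radius 1. By (4.4), the map $f\mapsto T(Gf)$ is bounded from $H^1(B)^*$ to $P_2$-solutions in $L^2(2B')$, with norm at most $CM(r)$.

Restriction of solutions from $L^2(2B')$ to $H^1(B')$ is a Hilbert–Schmidt operator with bounded norm. Indeed, by (2.1) it factors through $n$ embeddings $H^1\to L^2$ on intermediate balls, each with singular values $O(j^{-1/n})$. Thus $K\in H^1(B\times B')$. It satisfies $P_2K=0$ by construction, and $P_1K=0$ because $GP_1\varphi=\varphi$ for test functions $\varphi$.

Scale back and sum over $O(r^{-n})$ pairs of balls. On the set where $|z|$ is comparable to $r$ and $m$ lies in a fixed compact subset of $\mathcal A$, we get
$$\|K\|_2+r\|\nabla K\|_2\le Cr^{2-n/2}M(r).\tag{6.1}$$
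If the compact set lies in $\mathcal U$, we may replace $M(r)$ by 1.

**The order of the singularity.** Let $\eta=1/200$. Choose $\vartheta(m)$ compactly supported in $\{|m|<5/4,\ -2\eta<d<1/8\}\subset\mathcal A$ and equal to 1 on $\{|m|\le9/8,\ -\eta\le d\le1/10\}$. Choose $\vartheta_1(s)$ supported in $[\log^2N,N]$ and equal to 1 on $[\log^2N+1,N-1]$. Put $V=\vartheta\vartheta_1K$.

By (6.1), a dyadic shell $|z|\approx r$ contributes to $[P_jV]_{1/2}$ at most $CM(r)\sup e^{-F}$ through the derivatives of $\vartheta$. It contributes at most $Cr^{-1}M(r)\sup e^{-F}$ through those of $\vartheta_1$. We have $F\ge-\eta N/2$ on the support of $V$, and the derivatives are supported in four regions:

- Where $m$ lies in a compact subset of $\mathcal U$, $M(r)$ is replaced by 1.
- Where $d\ge1/10$, we have $F\ge s^{20}$, which dominates $\log M(r)$.
- Where $s\le\log^2N+1$, we have $r^{-1}M(r)\le\exp(C\log^{36}N)$.
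- Where $s\ge N-1$, we have $F\ge(N/2)^{20}$, which dominates $\log(r^{-1}M(r))$.

Proposition 5.1 therefore gives, for large $N$,
$$[V]_{-1/2}+\|e^\Phi V\|_Y\le e^{\eta N}.$$

Given a small $r$, take $N=20\log(1/r)$. Consider the set where $r/2\le|z|\le8r$ and $m$ belongs to
$$\mathcal O=\{|m|<9/8,\ |d|<\eta\}.$$
There $V=K$ and $\sigma<N/10$, so $e^{F+\eta N}\le Cr^{-1/4-25\eta}=Cr^{-3/8}$. Using also (2.1), we obtain for $r\le|z|\le4r$, locally in $m\in\mathcal O$,
$$r^{n/2}\|K\|_2\le Cr^{13/8},\qquad r^{n/2}\|K\|_Y\le Cr^{9/8},\qquad r^{n/2}\|\nabla K\|_2\le Cr^{5/8}.\tag{6.2}$$

**The operator $T$ is the identity in $\mathcal O$.** Let $\chi_r(z)=\chi(z/r)$, where $\chi=1$ for $|z|\le1$ and $\chi=0$ for $|z|\ge2$. If $u\in\mathcal S$ and $\chi'$ is a cutoff equal to 1 near $y$, then $u=G[P_1,\chi']u$ near $y$. Hence
$$Tu(y)=\int K(x,y)[P_1,\chi']u(x)\,dx .$$
The integral is independent of $\chi'$, since $P_1K=0$. So we may take $\chi'(x)=\chi_r(x-y)$.

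Let $\psi\in C_0^\infty(\mathcal O)$. Since $u\in H^1_{\rm loc}$, the first bound in (6.2) shows that the term containing $\nabla u$ contributes $O(r^{5/8})$ to $\int\psi Tu$. Replacing $\psi(y)u(x)$ by $\psi(m)u(m)$ causes an error of the same size. Thus
$$\int\psi\,Tu\,dy=\int c_r\,\psi u\,dm+O(r^{5/8}),\qquad c_r(m)=-\int K\,\Delta\chi_r\,dz.\tag{6.3}$$

The kernel satisfies (5.1) with $g=g'=0$. By (6.2), $r^{n/2}\Delta_zK$ is $O(r^{5/8})$ in $L^2_zH^{-1}_m$, and $r^{n/2}\nabla_m\cdot\nabla_zK$ is $O(r^{9/8})$ in $L^2_zL^{p'}_m$, locally in $m$. Integration by parts gives
$$c_r-c_{2r}=\int(\chi_{2r}-\chi_r)\Delta_zK\,dz,$$
$$\partial_{m_i}c_r=\int\Delta(z_i\chi_r)\,\nabla_m\cdot\nabla_zK\,dz+\int z_i\nabla\chi_r\cdot\nabla_m\Delta_zK\,dz .$$
The first expression is $O(r^{5/8})$ in $H^{-1}_{\rm loc}(\mathcal O)$, and the second is $O(r^{1/8})$ in $H^{-2}_{\rm loc}(\mathcal O)$. As $\mathcal O$ is connected, $c_{2^{-j}}$ converges in $H^{-1}_{\rm loc}$ to a constant $c$. By (6.3), $Tu=cu$ in $\mathcal O$. Since $\mathcal O$ meets $\mathcal U$, we have $c=1$.

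It follows that $(q_1-q_2)u=0$ in $\mathcal O$ for all $u\in\mathcal S$. By the Runge property the same holds for all local solutions. In a small ball $B\subset\mathcal O$, the solution $u=1-G(q_11_B)$ satisfies $\|u-1\|_B\le C\delta|B|^{1/p}$, so it is nonzero on more than half of $B$. Thus $\mathcal O\cap\{q_1\ne q_2\}$ has no points of density and is a null set.

But $\mathcal O$ contains a point of $\operatorname{supp}(q_1-q_2)$, by the definition of $d_*$. This contradiction proves Proposition 3.2, and with it Theorem 1.1. $\square$

## 7 Dirichlet and Neumann data on disjoint sets

We now prove Theorem 1.2. A Möbius transformation takes the ball to $\{x_n>0\}$ and the two closed caps to the boundary sets $\{|x|\le a\}$ and $\{|x|\ge b\}\cup\{\infty\}$, with $a<b$.

Choose $a<a'<b'<b$. Let $V_1,V_2$ be different translates of a nonzero nonnegative function in $C_0^\infty(\mathbf R)$, both supported in $(\log a',\log b')$. Consider the potentials $|x|^{-2}V_j(\log|x|)$. They vanish near $0$ and $\infty$, so they correspond to distinct nonnegative $q_1,q_2\in C^\infty(\overline\Omega)$.

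With $t=\log|x|$, the Dirichlet problem becomes that of $-\partial_t^2+L+V_j(t)$ on $\mathbf R\times S^{n-1}_+$. Here $L$ is the positive Dirichlet Laplacian of the hemisphere plus $(n-2)^2/4$. On an eigenspace of $L$ with eigenvalue $\lambda^2$, $\lambda>0$, the Green kernel is
$$e^{-\lambda(t'-t)}/W_j(\lambda)\qquad\text{for }t<\log a',\quad t'>\log b'.$$
The number $W_j(\lambda)$ is the Wronskian of the solution equal to $e^{\lambda t}$ near $-\infty$ and the solution equal to $e^{-\lambda t}$ near $+\infty$.

Translating the potential by $c$ translates these solutions and multiplies them by $e^{\lambda c}$ and $e^{-\lambda c}$. Hence $W_1=W_2$. Let $O_D,O_N\subset\Omega$ correspond to $|x|<a'$ and $|x|>b'$. We have shown that the two Green operators $G_1,G_2$ of $\Omega$ give the same result in $O_N$ for sources in $O_D$.

Let $f$ be supported in $\Gamma_D$. Extend it to $\tilde f\in H^1(\Omega)$ supported in the region corresponding to $|x|\le(a+a')/2$. The solutions with boundary value $f$ are $u_j=\tilde f+G_j\Delta\tilde f$, and they agree in $O_N$. Their normal derivatives therefore agree on $\Gamma_N$, which is (1.2). $\square$
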